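# On spectral multiplicities for actions of amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is shown that a countably infinite amenable group has, for every nonempty set $E$ of positive integers, a free mixing action whose Koopman representation is of type I with multiplicity set $E$, unless the regular representation of the group has a quaternionic part. In the latter case no free action has simple spectrum.

## 0. Introduction

Let $T$ be an action of a countably infinite group $G$ on a standard probability space $(X,\mu)$, preserving $\mu$. Denote by $U_T$ its *Koopman representation* in $L^2_0(X,\mu)$. A unitary representation has *simple spectrum* if its commutant is Abelian. For $E\subset\mathbb N\cup\{\infty\}$, we write $\mathcal M(T)=E$ if
$$U_T\cong\bigoplus_{n\in E}n\cdot U_n,$$
where the $U_n$ are nonzero, pairwise disjoint and have simple spectrum. For Abelian $G$, this is the usual set of spectral multiplicities. For general $G$, the existence of such a decomposition is already a strong condition: it says that $U_T$ is of type I. We study the following problem.

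— *Which sets have the form $\mathcal M(T)$ for free ergodic actions of a non-Abelian group?*

Earlier work deals with Abelian groups; see the survey [Da3]. For $G=\mathbb Z$, the known sets include those containing 1 [KwL], those containing 2 [KaL], [Da1], and the singletons [Ag]. Mixing realizations are given in [Da2] and [Ti1]. Other Abelian groups are treated in [DaL], [DaS] and [So]. These papers use cyclic vectors and weak limits of single group elements. Without commutativity, a cyclic vector no longer gives simple spectrum. We have found no published result realizing even $\{1\}$ for a general amenable group.

In fact $\{1\}$ is not always realizable. A finite dimensional irreducible representation is *quaternionic* if it commutes with an antiunitary operator whose square is $-1$. We say that $G$ *has a quaternionic part* if such representations have positive measure in the central decomposition of the regular representation.

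**Main Theorem.** *For a countably infinite amenable group $G$, the following are equivalent.*

1. *$G$ has no quaternionic part.*
2. *For every $E\subset\mathbb N\cup\{\infty\}$ with $E\cap\mathbb N\neq\emptyset$, there is a free mixing action $T$ of $G$ with $\mathcal M(T)=E$.*
3. *$G$ has a free action with simple spectrum.*

Condition (1) holds for Abelian groups, ICC groups, torsion free nilpotent groups, and all groups whose von Neumann algebra is of type II. It fails for $\langle a,b\mid b^4=1,\ bab^{-1}=a^{-1}\rangle$.

The multiplicities are produced by known symmetries: an auxiliary non-Abelian group as in [Ag], and a compact Abelian extension with orbit counting as in [KwL], [KaL] and [Da1]. The main work is to exclude all other multiplicities. This is done by estimates in the group von Neumann algebra (Section 2). They are transferred to mixing actions by Matheron's dead leaves model [Ma] (Section 3).

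## 1. Algebraic lemma

The next statement is an exponent 2 analogue of the Algebraic Lemma of [Da1], and is also proved by adjoining distant translates. Exponent 2 will keep all our characters real. Let $V$ be a countably infinite group of exponent 2, acting by translations on $\mathbb F_2[V]$.

**Algebraic Lemma.** *For every nonempty $E'\subset\{2,3,\dots,\infty\}$ there is a subspace $D\subset\mathbb F_2[V]$ with $\{\#(V\chi\cap D)\mid 0\ne\chi\in D\}=E'$.*

*Proof.* Put $m_D(\chi):=\#(V\chi\cap D)$. Suppose that $D\subset\mathbb F_2[V']$ for a finite subgroup $V'$. Take $0\neq\chi\in D$ and $v\notin V'$, and set $D':=D\oplus\mathbb F_2v\chi$. Only elements of $V'\cup vV'$ can move a nonzero element of $D'$ into $D'$. Let $u\in V'$ and $0\ne\psi\in D$. Comparing the parts supported on $V'$ and $vV'$, we find:

- $u\psi\in D'$ iff $u\psi\in D$, and $vu\psi\in D'$ iff $u\psi=\chi$;
- $u(\psi+v\chi)\in D'$ iff $u\psi\in D$ and $u\chi=\chi$;
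- if $vu(\psi+v\chi)\in D'$, then $u\psi=\chi$ and $u\chi=\psi$, so this translate is $\psi+v\chi$ itself.

Thus the count for the orbit of $\chi$ grows by one, and the other old counts do not change. Moreover, $m_{D'}(\psi+v\chi)\le m_D(\psi)$ and $m_{D'}(\chi+v\chi)=1$.

Start with $D=\{0,1\}$ and give the orbit of $1$ a target in $E'$. Apply the operation repeatedly to orbits whose count is below their target, serving them in a queue. At each step, give the orbit of $\chi+v\chi$ the next term of a sequence listing $E'$. Give every other new orbit a target in $E'$ not smaller than its count; this is possible by the inequality above. The process never stops, since $1\notin E'$. The union of the resulting subspaces is as required. ∎

## 2. Mean of squares, sparse sets

Let $\Gamma$ be a countably infinite amenable group, $M$ its von Neumann algebra and $\tau$ the canonical trace. We regard $\mathbb C[\Gamma]\subset M\subset\ell^2(\Gamma)$. We write $a^\natural$ for the center-valued trace, and $a\mapsto a^\top$ for the linear $*$-antiautomorphism extending $g\mapsto g^{-1}$.

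Let $p_{\rm I},p_{\rm II}$ be the central projections onto the type I and type II summands. We use the following theorem of Formanek [Fo] (see also [Ta]): if $p_{\rm I}\ne0$, then $Mp_{\rm I}$ is the von Neumann algebra of a virtually Abelian quotient of $\Gamma$. In particular, the type I fibers of $M$ are matrix algebras of size at most some $d_0=d_0(\Gamma)$.

Fix a symmetric Følner sequence, and let $\mathfrak m$ be an ultralimit of the averages over it. Means of $M$-valued functions are taken weakly. Put $s:=\mathfrak m_c\,c^2$. This is a central self-adjoint element of $\ell^1(\Gamma)$. For $a\in M$,
$$\mathfrak m_c\,c=0,\qquad \mathfrak m_c\,cac^{-1}=a^\natural,\qquad \mathfrak m_c\,cac=sa^\top. \tag{2-1}$$
The same holds with $c^{-1}$ in place of $c$. For the last identity, note that $ctc=t^{-1}(tc)^2$ for $t\in\Gamma$, and use $\ell^2$-continuity in $a$.

**Lemma 2.1.** (i) *On a $d\times d$ matrix fiber, $s=\epsilon/d$, where $\epsilon\in\{1,0,-1\}$ is the Frobenius–Schur indicator. Also $sp_{\rm II}=0$. Hence $\Gamma$ has no quaternionic part iff $s\ge0$.*

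(ii) *$\mathfrak m_c\|p_{\rm II}(ac)^\natural\|_2=0$ for each $a\in M$.*

*Proof.* (i) In a matrix fiber, Følner averages converge to the Haar integral over the closure of $\Gamma$. The first claim is therefore the Frobenius–Schur formula.

Let $e\le p_{\rm II}$ be a central projection, and choose a projection $k$ with $k^\natural=e/N$. By (2-1) and the Cauchy–Schwarz inequality,
$$|\tau(se)|/N=|\mathfrak m_c\langle kck^\top,kc^{-1}k^\top\rangle|\le\tau\big(k\,(k^\top)^\natural\big)\le N^{-2}.$$
Letting $N\to\infty$ gives $\tau(se)=0$.

(ii) In a II$_1$ fiber, $c\mapsto\operatorname{tr}(ac)$ is a coefficient of a representation without finite dimensional subrepresentations. So the Følner averages of its squared modulus tend to 0. Integrate over the fibers. ∎

For tuples $(c_1,\dots,c_R)$ with $R\ge2$, let $\mathfrak m$ denote the iterated mean. "Almost all tuples" refers to this mean. We will often use the following rule.

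$(*)$ *The trace of a product in which some $c_i^{\pm1}$ occurs exactly once has mean zero.*

Indeed, after averaging the inner variables, it is an $\ell^2$-bounded linear functional evaluated at $c_i^{\pm1}$. In particular, such a word in $\Gamma$ almost never equals a given element.

Put
$$z:=R^{-1/2}\sum_ic_i,\qquad \zeta:=zz^*-1=R^{-1}\sum_{i\ne j}c_ic_j^{-1}.$$
By $(*)$ and (2-1),
$$\mathfrak m\,\tau(a\zeta b\zeta)=(1-R^{-1})\big(\tau(a^\natural b^\natural)+\tau(sab^\top)\big).$$
From now on $p$ is a central projection with $sp\ge0$. Then
$$\mathfrak m\,\tau(a\zeta b\zeta)\ge\tfrac12\tau(a^\natural b^\natural)\qquad\text{for } a,b\ge0 \text{ with } a\in pM. \tag{2-2}$$

Fix a finite $S\subset\Gamma$ and $\theta>0$. Call $b$ *sparse* if $b=|C|^{-1/2}\sum_{c\in C}c$ for a finite set $C$, and the coefficients of $bb^*$ vanish on $S\setminus\{1\}$ and are at most $\theta$ off $1$. The coefficient at $t$ equals $|C\cap tC|/|C|$. Enlarging $S$, we assume that it contains $1$ and every finite conjugacy class that it meets.

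**Lemma 2.2.** *If $w$ is sparse and $R\ge2/\theta$, then $wz$ and $zw$ are sparse for almost all tuples.*

*Proof.* Put $r:=ww^*$. We have
$$wzz^*w^*=r+R^{-1}\sum_{i\ne j}wc_ic_j^{-1}w^*,\qquad zrz^*=R^{-1}\sum_ic_irc_i^{-1}+R^{-1}\sum_{i\ne j}c_irc_j^{-1}.$$
Each summand with $i\ne j$ has coefficients at most 1. By $(*)$, for almost all tuples its support misses $S$, the support of the diagonal part, and the supports of the summands with a different set $\{i,j\}$.

The diagonal part has coefficients at most $\theta$ off $1$. It remains to check that $c_ituc_i^{-1}$-type terms do not enter $S$; precisely, that $c_itc_i^{-1}\notin S$ for $1\ne t\in\operatorname{supp}r$. If the class of $t$ is finite, this holds by the choice of $S$. Otherwise $t^\natural=0$, and it holds for almost all $c_i$ by (2-1). ∎

The next lemma is a noncommutative relative of Bourgain's singularity argument for rank-one maps [Bo].

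**Lemma 2.3.** *For each $\varepsilon>0$ there are a sparse $w$ and a projection $q\le p$ such that*
$$\tau(q)<\varepsilon,\qquad \|(p-q)w\|_2<\varepsilon,\qquad \|p_{\rm II}((ww^*)^\natural-1)\|_2<\varepsilon.$$

*Proof.* Let $\mathcal W\ni1$ be the set of sparse elements satisfying the last inequality. Fix $R\ge2/\theta$. If $w\in\mathcal W$, then $(wzz^*w^*)^\natural=(ww^*)^\natural+(w^*w\zeta)^\natural$. So $wz\in\mathcal W$ for almost all tuples, by Lemmas 2.1(ii) and 2.2.

Put
$$r:=ww^*,\quad \varrho:=(1+r)^{-1},\quad \Psi(w):=\tau(p\varrho),\quad k:=pw^*\varrho^2w,\quad A:=\varrho^{1/2}w\zeta w^*\varrho^{1/2}.$$
Then $-1<A\le R$, so $(1+A)^{-1}\ge1-A+A^2/(1+R)$. Since $w^*\varrho w\ge k$,
$$\Psi(wz)=\tau\big(p\varrho(1+A)^{-1}\big)\ge\Psi(w)-\tau(k\zeta)+\frac{\tau(k\zeta k\zeta)}{1+R}.$$
Taking means and using (2-2), we get $\sup_{\mathcal W}\Psi\ge\Psi(w)+\tau(k)^2/(2+2R)$. Since $\Psi\le1$, the quantity $\tau(k)=\tau(pr(1+r)^{-2})$ takes arbitrarily small values on $\mathcal W$.

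Fix $L>1/\varepsilon$ and let $q:=p1_{[L,\infty)}(r)$. Then $\tau(q)\le1/L$ and $\|(p-q)w\|_2^2\le(1+L)^2\tau(k)$. ∎

For $x,y\in M$ put $\delta(x,y):=\|xx^*-yy^*\|_1+\|xy^*\|_1$.

**Lemma 2.4.** *There is $\gamma=\gamma(\Gamma)>0$ with the following property. For all $S,\theta$ and $x,y\in pM$, there is a sparse $b$ such that*
$$\delta(xb,yb)\ge\gamma(\|x\|_2^2+\|y\|_2^2).$$

*Proof.* The quantity $\delta$ is additive over central summands. At the cost of a factor 2, we may assume that $x,y$ both lie in $Mp_{\rm I}$ or both lie in $Mp_{\rm II}$. By Lemma 2.2, it suffices to bound the mean of $\delta(xb,yb)$ for $b=z$ or $b=zw$, with $w$ sparse and $R$ large.

**[I]** Take $b=z$. Put $\alpha:=(x^*x)^\natural$, $\beta:=(y^*y)^\natural$ and $\varphi:=(\alpha\beta)^{1/2}$. Write $x=\alpha^{1/2}x_1$ and $y=\beta^{1/2}y_1$, where $(x_1^*x_1)^\natural$ and $(y_1^*y_1)^\natural$ are the supports of $\alpha$ and $\beta$. Then $\|x_1\|^2,\|y_1\|^2\le d_0$.

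Let $B:=x_1\zeta y_1^*$. By (2-2), $\mathfrak m\tau(\varphi|B|^2)\ge\tau(\varphi)/2$. In the expansion of $\zeta^4$, only $O(R^4)$ index tuples have every index repeated. So by $(*)$,
$$\mathfrak m\tau(\varphi|B|^4)\le d_0^4\,\mathfrak m\tau(\varphi\zeta^4)\le C_0d_0^4\tau(\varphi)$$
with an absolute constant $C_0$. The inequality $t^2\le Lt+t^4/L^2$, with $L$ large, now gives
$$\mathfrak m\|x\zeta y^*\|_1=\mathfrak m\tau(\varphi|B|)\ge\gamma_1\tau(\varphi),\qquad \gamma_1=\gamma_1(d_0)>0.$$

Put $\Delta:=\mathfrak m\,\delta(xz,yz)$. Since $xz(yz)^*=xy^*+x\zeta y^*$, we have $\Delta\ge\gamma_1\tau(\varphi)-\delta(x,y)$. Since $\mathfrak m\zeta=0$, convexity gives $\Delta\ge\delta(x,y)\ge\|\alpha-\beta\|_1$. As $\varphi+|\alpha-\beta|\ge(\alpha+\beta)/2$, we conclude that
$$(1+2/\gamma_1)\Delta\ge\tfrac12(\|x\|_2^2+\|y\|_2^2).$$

**[II]** Put $a:=x^*x-y^*y$ and $a_0:=a-a^\natural$. For any $b$, let $X:=xb$, $Y:=yb$ and
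$$N:=X^*X-Y^*Y=a^\natural b^*b+b^*a_0b.$$
The element $a^\natural b^*b$ has the same $L^1$-norm as its center-valued trace, and $N^\natural=(XX^*-YY^*)^\natural$. Therefore
$$\|N\|_1\le\|XX^*-YY^*\|_1+2\|b^*a_0b\|_1.$$
By the Powers–Størmer inequality,
$$\|XY^*\|_1\ge\tau(|X||Y|)\ge\tfrac12(\|X\|_2^2+\|Y\|_2^2-\|N\|_1).$$
Hence
$$\delta(X,Y)\ge\tfrac12(\|X\|_2^2+\|Y\|_2^2)-\|b^*a_0b\|_1. \tag{2-3}$$

We make the last term small, in the spirit of excision [AAP]. Take $w,q$ from Lemma 2.3, and put $r:=ww^*$ and $b:=zw$. Then
$$\mathfrak m\|X\|_2^2=\tau(x^*xr^\natural)\ge\|x\|_2^2-\varepsilon\|x\|^2,$$
and similarly for $Y$. Write $z^*a_0z=B_0+B_1$, where
$$B_0:=R^{-1}\sum_ic_i^{-1}a_0c_i,\qquad B_1:=R^{-1}\sum_{i\ne j}c_i^{-1}a_0c_j.$$
Since $a_0^\natural=0$, we have $\mathfrak m\|B_0\|_2^2=\|a_0\|_2^2/R$.

Let $f$ be a projection. By $(*)$, two vectors $fc_i^{-1}a_0c_jw$ are orthogonal in the mean unless they have the same set $\{i,j\}$. Thus, by (2-1),
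$$\mathfrak m\|fB_1w\|_2^2\le2\tau(f^\natural a_0r^\natural a_0)\le2\|a_0\|^2\tau(p_{\rm II}fr^\natural)\le2\|a_0\|^2(\tau(f)+\varepsilon).$$
Apply this with $f=q$ and $f=1$ in the estimate
$$\|b^*a_0b\|_1\le\|w\|\,\|B_0\|_2+\|qB_1w\|_2+\|(p-q)w\|_2\|B_1w\|_2.$$
Choosing first $\varepsilon$ small and then $R$ large, we make $\mathfrak m\|b^*a_0b\|_1$ arbitrarily small. Now (2-3) gives $\mathfrak m\,\delta(X,Y)\ge\frac13(\|x\|_2^2+\|y\|_2^2)$. ∎

## 3. Dead leaves, finite groups of symmetries

For vectors $\xi,\eta$ in a representation $U$ of $G$, regard $\omega_{\xi,\eta}(g):=\langle U(g)\xi,\eta\rangle$ as a functional on $C^*(G)$. Put
$$\delta(\xi,\eta):=\|\omega_{\xi,\xi}-\omega_{\eta,\eta}\|+\|\omega_{\xi,\eta}\|.$$
For the regular representation $\lambda$, this agrees with the notation of Section 2. Recall that $\|\omega_{\xi,\eta}\|\le\|\xi\|\|\eta\|$. Multiplication by a normalized positive definite function does not increase the norm of a functional.

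**Lemma 3.1.** *If $U$ has simple spectrum, then $\delta(\xi,\eta)\ge\frac12(\|\xi\|^2+\|\eta\|^2)$ for all $\xi,\eta$. Otherwise $\delta(\xi,\eta)=0$ for some nonzero $\xi,\eta$.*

*Proof.* In the first case $U(G)''=\int^\oplus B(H_t)\,dt$. Hence
$$\delta(\xi,\eta)\ge\int\Big(\big|\|\xi_t\|^2-\|\eta_t\|^2\big|+\|\xi_t\|\|\eta_t\|\Big)dt\ge\int\max(\|\xi_t\|^2,\|\eta_t\|^2)\,dt.$$
In the second case the commutant contains a nonzero partial isometry $v$ with $v^2=0$. Take $\xi$ in its initial space and $\eta=v\xi$. ∎

Let a group $Q$ act by homeomorphisms on a zero dimensional compact metric alphabet $\mathcal A$. Then $G\times Q$ acts on $\mathcal A^G$, with $(gu)(h):=u(hg)$. *Cylinder functions* are the locally constant functions. For an invariant measure $\mu$ and cylinder functions $f,f'$, put
$$\operatorname{cov}_\mu(f,f')(g):=\langle U(g)f,f'\rangle-\mu(f)\overline{\mu(f')}.$$

Let $\mathcal N$ be the set of $G\times Q$-invariant probability measures that are mixing for $G$. Give it the topology of weak$^*$ convergence together with uniform convergence on $G$ of each covariance. This is a symbolic version of Tikhonov's leash topology [Ti2]. The space $\mathcal N$ is Polish, being closed in the product of the simplex of invariant measures with countably many copies of $c_0(G)$.

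For cylinder functions $\xi,\eta$, the map $\mu\mapsto\delta_\mu(\xi,\eta)$ is weak$^*$ lower semicontinuous.

In the rest of this section, $\mathcal A$ and $Q$ are finite. Let $F,C\subset G$ be finite sets such that the translates $Fc$, $c\in C$, are disjoint. Put $L:=FC$. Let $(u_c)_{c\in C}$ be a random family in $\mathcal A^G$ whose law is invariant under the diagonal action of $Q$. For a cylinder function $f$, define
$$m(f):=|L|^{-1}\sum_{h\in F,\,c\in C}\mathbb E f(hu_c),\qquad X_f(hc):=|L|^{-1/2}\big(f(hu_c)-m(f)\big).$$
Set $X_f=0$ off $L$, so that $X_f$ is a random vector in $\ell^2(G)$.

**Lemma 3.2.** *There are a finite range factor $u$ of an i.i.d. process on $G$, with law $\nu\in\mathcal N$, and functions $\tilde f$ of that process, with the following properties.*

(i) *$|\tilde f|\le\|f\|_\infty$ and $\mathbb E\tilde f=m(f)$. If $f$ depends on the coordinates in $W$, then*
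$$\mathbb P(\tilde f\ne f(u))\le3\sum_{g\in W}|gF\setminus F|/|F|.$$

(ii) *With $\varkappa(g):=|L\cap gL|/|L|\ge|F\cap gF|/|F|$,*
$$\operatorname{cov}(\tilde f,\tilde f')(g)=\frac{\mathbb E\langle\lambda(g)X_f,X_{f'}\rangle}{2-\varkappa(g)}.$$

*Proof.* Give each $t\in G$ an independent uniform priority in $[0,1]$ and an independent copy $(u_{t,c})_c$ of the family. The leaf $t$ covers $Lt$ and carries the symbol $u_{t,c}(h)$ at $hct$. Let $u(g)$ be the symbol of the *top* leaf at $g$, that is, the covering leaf of least priority. The law of $u$ is $Q$-invariant. It is mixing, being a factor of a Bernoulli shift.

If $t$ is the top leaf at $1$ and $hct=1$, put $\tilde f:=f(hu_{t,c})$. The pair $(h,c)$ is uniform in $F\times C$. We have $\tilde f=f(u)$ whenever $Wh\subset F$ and $t$ is the top leaf on all of $W$. The top leaves at $1$ and $g$ differ with probability at most $2|gF\setminus F|/|F|$. This proves (i).

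For (ii), consider the $|L|(2-\varkappa(g))$ leaves covering $1$ or $g^{-1}$, and take the one of least priority. Suppose it covers only one of the two sites. Then the top leaf at the other site is conditionally uniform and carries an independent family, so the conditional covariance is zero. The remaining leaves cover both sites and give the stated formula. ∎

Take $C=\{1\}$ and let $u_1$ have an invariant law $\mu$. Denote the resulting measure by $\mu_F$. In this case the right side of (ii) is $\operatorname{cov}_\mu(f,f')\varkappa/(2-\varkappa)$. We obtain:

**Corollary 3.3.** *As $F$ runs through a Følner sequence, $\mu_F\to\mu$ weak$^*$. Moreover, $\operatorname{cov}_{\mu_F}(f,f')\to\operatorname{cov}_\mu(f,f')$ uniformly whenever the latter belongs to $c_0(G)$.*

**Proposition 3.4.** *Suppose that $G$ has no quaternionic part. Let $e_1,\dots,e_N\in\mathbb C[Q]$ be minimal projections belonging to pairwise inequivalent nontrivial irreducible representations that are realizable over $\mathbb R$. Then for generic $\nu\in\mathcal N$, the representation of $G$ in $\bigoplus_iU(e_i)L^2(\nu)$ has simple spectrum.*

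*Proof.* Let $e,e'$ be two of these projections, possibly equal, and let $\rho,\rho'$ be the corresponding representations. We find $\gamma>0$ with the following property. For all cylinder functions $\xi=U(e)\xi$ and $\eta=U(e')\eta$, and all $\varepsilon>0$, the open set
$$\{\nu\mid\delta_\nu(\xi,\eta)>\gamma(\|\xi\|_\nu^2+\|\eta\|_\nu^2)-\varepsilon\} \tag{3-1}$$
is dense. By Baire's theorem and Lemma 3.1, the summands then generically have simple spectrum. They are also pairwise disjoint, because $\omega_{\xi,\eta}=0$ when $e\ne e'$.

Fix $\mu\in\mathcal N$ and a finite family $\mathcal F\ni\xi,\eta$ of cylinder functions. By Corollary 3.3, we may assume that $\mu$ is a finite range factor of an i.i.d. process. Put $\Gamma:=G\times Q$, with Følner sets $F\times Q$. Below, $o(1)$ refers to $F$ running through a Følner sequence.

For $u^0\in\mathcal A^G$, let $m(f)$ be the average of $f(hku^0)$ over $(h,k)\in F\times Q$. Define $x_f\in\mathbb C[\Gamma]$, supported on $F\times Q$, by
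$$x_f(h,k):=(|F||Q|)^{-1/2}\big(f(hku^0)-m(f)\big).$$
We can choose $u^0$ so that, for $f,f'\in\mathcal F$ and uniformly in $g\in G$,
$$m(f)=\mu(f)+o(1),\qquad\langle\lambda(g)x_f,x_{f'}\rangle=\operatorname{cov}_\mu(f,f')(g)+o(1). \tag{3-2}$$
Indeed, take $u^0$ at random with law $\mu$ and center by $\mu(f)$ instead of $m(f)$. The inner product then has expectation $\operatorname{cov}_\mu(f,f')(g)|F\cap gF|/|F|$. By the bounded differences inequality, deviations of fixed size have probability exponentially small in $|F|$, uniformly in $g$. Only the at most $|F|^2$ elements $g\in FF^{-1}$ matter. The same inequality controls $m(f)$.

Apply Lemma 3.2 with $u_c:=kk_c^{-1}u^0$. Here $k\in Q$ is uniform, and the $k_c\in Q$, specified below, are independent of $k$. With $b:=|C|^{-1/2}\sum_c(c,k_c)$,
$$\mathbb E\langle\lambda(g)X_f,X_{f'}\rangle=\mathbb E\langle\lambda(g)x_fb,x_{f'}b\rangle.$$
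Suppose that $|C\cap tC|\le\theta'|C|$ for all $t\ne1$. A term with $c\ne c'$ contributes only if $cc'^{-1}\in F^{-1}g^{-1}F$. So the last expression differs from $\langle\lambda(g)x_f,x_{f'}\rangle$ by at most $\theta'|F|^2\|x_f\|_2\|x_{f'}\|_2$.

Take $\theta':=|F|^{-3}$. By (3-2) and Lemma 3.2, the means and covariances of $\mathcal F$ under $\nu$ are then uniformly within $o(1)$ of those under $\mu$.

Put $x:=x_\xi$ and $y:=x_\eta$. The functions $\xi,\eta$ have mean zero for every $Q$-invariant measure. Hence $\|x\|_2=\|\xi\|_\nu+o(1)$, and similarly for $y$. Multiplication by $2-\varkappa$ has norm at most 3, so
$$3\delta_\nu(\xi,\eta)\ge\|\mathbb E\omega_{xb,xb}-\mathbb E\omega_{yb,yb}\|+\|\mathbb E\omega_{xb,yb}\|-o(1). \tag{3-3}$$
All functionals here are taken on $G$.

**[I]** Let $e=e'$, and let $p\in\mathbb C[Q]$ be the central projection of $\rho$. Since $\rho$ is real, $s_\Gamma p=s_Gp/\dim\rho\ge0$. Also $x=ex$ and $y=ey$. Choose a nonrandom $b$ by Lemma 2.4, with $S\supset F^{-1}F\times Q$ and $\theta=\theta'/|Q|$. It has the required form.

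For $k\in Q$ we have $eke=\phi(k)e$, where $\phi$ is a normalized positive definite function. Thus the coefficients of $xb$ and $yb$ on $\Gamma$ are their coefficients on $G$ multiplied by $\phi$. Their norms on $G$ are therefore at least their norms on $\Gamma$. So (3-3) is at least $\gamma(\Gamma)(\|x\|_2^2+\|y\|_2^2)-o(1)$.

**[II]** Let $\rho\not\cong\rho'$. As in [Da1], we separate the two components by averaged characters. Choose $k_0\in Q$ at which the normalized characters of $\rho$ and $\rho'$ differ. Let the $k_c$ be independent, equal to $1$ with probability $1/2$, and otherwise uniform on the conjugacy class of $k_0$. Then $\mathbb Ek_c$ acts in $\rho$ and $\rho'$ as distinct scalars $l,l'\in[0,1]$.

Take $w=|C|^{-1/2}\sum_{c\in C}c$ and $q$ from Lemma 2.3 for the group $G$. Use $p=1$, $S\supset F^{-1}F$, $\theta=\theta'$, and a tolerance $\varepsilon'$ as small as we wish. Then
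$$\mathbb E\omega_{xb,xb}=l^2\omega_{xw,xw}+(1-l^2)\omega_{x,x},$$
and likewise for $y$ with $l'$.

View $x$ and $y$ as families $(x_k)_{k\in Q}$ and $(y_k)_{k\in Q}$ in $\mathbb C[G]$. Let $P$ be the join of the range projections of all $x_kq$ and $y_kq$. Then $\tau(P)\le2|Q|\varepsilon'$ and $\|(1-P)x_kw\|_2\le\|x_k\|\varepsilon'$. Hence, as $\varepsilon'\to0$,
$$\omega_{xw,xw}(P)\to\|x\|_2^2,\qquad \omega_{x,x}(P)\to0,$$
and the same holds for $y$.

Evaluate the first functional in (3-3) at $P$ and at $1$. Its norm is at least $\big|l^2\|x\|_2^2-l'^2\|y\|_2^2\big|-o(1)$, and at least $\big|\|x\|_2^2-\|y\|_2^2\big|$. So it is at least
$$\tfrac14|l^2-l'^2|(\|x\|_2^2+\|y\|_2^2)-o(1).$$

In both cases, $\nu$ belongs to (3-1) for large $F$, with $\gamma$ depending only on $G$ and $Q$. ∎

## 4. Proof of Main Theorem

The implication (2)⇒(3) is obvious.

### (1)⇒(2)

Put $n:=\min E$. Let $V:=\bigoplus_{j\ge1}(\mathbb Z/2)^n$, with $\mathbb Z/n$ permuting the coordinates of each summand cyclically. Put
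$$\Lambda:=V\rtimes\mathbb Z/n,\qquad K:=(\mathbb Z/2)^\Lambda,\qquad Z:=K^G.$$
The dual group of $K$ is $\mathbb F_2[\Lambda]$. The group $K\rtimes\Lambda$ acts affinely on the alphabet $K$. Let $\mathcal N$ be the corresponding space of mixing measures on $Z$.

Let $V_l$ be the sum of the first $l$ summands, and let $\Lambda_l:=V_l\rtimes\mathbb Z/n$. Denote by $\pi_l:\Lambda\to\Lambda_l$ the natural retraction. Define $K_l$, $Z_l$ and $\mathcal N_l$ from $\Lambda_l$ in the same way, and put $Q_l:=K_l\rtimes\Lambda_l$. Every cylinder function on $Z$ factors through some restriction map $Z\to Z_l$.

An invariant measure $\nu$ on $Z_l$ has two invariant extensions to $Z$, both with marginal $\nu$.

- The measure $\nu^\circ$ places independent copies of $\nu$ on the left cosets of $\Lambda_l$. It is mixing for $V$. It is mixing for $G$ if $\nu$ is.
- The measure $\hat\nu$ is the law of $\iota u+a$. Here $u$ has law $\nu$, $(\iota u)(g):=u(g)\circ\pi_l$, and $a\in K$ is independent and Haar distributed.

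For $\chi\in\mathbb F_2[V]$, let $H_\chi\subset L^2(Z,\mu)$ be the $\chi$-eigenspace of $K$. Call a character of $V_j$ *regular* if it is nontrivial and has trivial stabilizer in $\mathbb Z/n$. We define two kinds of $G$-invariant subspaces, called *cells*.

(A) Choose one $\chi$ from each nonzero $V$-orbit in $\mathbb F_2[V]$. Its stabilizer $B$ in $\Lambda$ is a finite subgroup of $V$. The cells are the eigenspaces of $B$ in $H_\chi$.

(B) For each $j\ge1$, consider the regular characters of $V_j$ whose restriction to $V_{j-1}$ is not regular. Choose one character $\phi$ from each of their $\mathbb Z/n$-orbits. The cell is the $\phi$-eigenspace of $V_j$ in $H_0$.

The cells are mutually orthogonal, and cylinder functions are dense in each.

**Lemma 4.1.** *For generic $\mu\in\mathcal N$:*

(a) *the sum of all cells has simple spectrum;*

(b) *$H_0\ominus\mathbb C$ is the orthogonal sum of the $\mathbb Z/n$-translates of the cells of type* (B);

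(c) *$G$ acts freely on $Z/K$.*

*Proof.* (a) It suffices to treat finitely many cells. Let $\xi,\eta$ be cylinder functions in their sum, and let $\varepsilon>0$. By Lemma 3.1, it is enough to show that the weak$^*$ open set
$$O:=\{\mu\mid\delta_\mu(\xi,\eta)>\tfrac12(\|\xi\|_\mu^2+\|\eta\|_\mu^2)-\varepsilon\}$$
meets $\mathcal N$ in a dense set.

Fix $\mu\in\mathcal N$ and a finite family $\mathcal F$ of cylinder functions. Take $l$ so large that $\mathcal F$, $\xi$ and $\eta$ factor through $Z_l$, and the data defining our cells lie in $V_l$.

Let $\nu\in\mathcal N_l$. On each cell of $L^2(\hat\nu)$, the map $f\mapsto f\circ\iota$ is a $G$-equivariant isometry into $L^2(Z_l,\nu)$. A cell of type (A) is mapped into the eigenspace of the character $\chi\phi$ of $K_l\rtimes B$, where $\phi$ is the character of $B$ defining the cell. A cell of type (B) is mapped into the sum of the eigenspaces of the characters of $K_l\rtimes V_l$ that are trivial on $K_l$ and extend $\phi$.

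By the little group method, all these characters induce nontrivial irreducible representations of $Q_l$. Our choice of orbit representatives makes them pairwise inequivalent. They are real, since the characters take the values $\pm1$. By Frobenius reciprocity, the eigenprojections are minimal in $\mathbb C[Q_l]$.

By Proposition 3.4, we can therefore choose $\nu$ arbitrarily close to the marginal of $\mu$ so that the sum of our cells in $L^2(\hat\nu)$ has simple spectrum. Then $\hat\nu\in O$. Membership in $O$ depends only on the $Z_l$-marginal. Hence $\nu^\circ\in O\cap\mathcal N$, and $\nu^\circ$ approximates $\mu$ on $\mathcal F$.

(b) Consider the infinite subgroups $V$ and $\{v+tv\mid v\in V\}$, $0\ne t\in\mathbb Z/n$. Their ergodicity is a $G_\delta$ condition. It holds for all the measures $\nu^\circ$, which are dense in $\mathcal N$.

Under this condition, the spectral measure of $V$ on $H_0\ominus\mathbb C$ gives no mass to the trivial character or to characters fixed by some $t\ne0$. Every other character of $V$ has a regular restriction to some $V_j$. This gives (b).

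(c) For $g\ne1$, the set $\{u\mid gu\in u+K\}$ is closed. So the condition that it be null is $G_\delta$. To prove density, add to $u$ an independent Bernoulli noise on $G\times\Lambda$ with small parameter $\varepsilon$. The resulting measure is in $\mathcal N$ and is close to the original one.

Fix $h\notin\{1,g\}$. The relation $gu\in u+K$ implies $u(hg)-u(h)=u(g)-u(1)$. For each coordinate in $\Lambda$, this equation contains the noise at $h$ exactly once. Given the original configuration, these equations are independent and each holds with probability at most $1-\varepsilon$. So they hold simultaneously with probability 0. ∎

Fix $\mu$ as in Lemma 4.1. Apply the Algebraic Lemma to $E':=E\setminus\{1\}$; if $E=\{1\}$, take $D=0$. Let $T$ be the action of $G$ on $Z/D^\perp$, where $D^\perp\subset K$ is the annihilator of $D$. It is mixing, and it is free by (c). Its Koopman representation acts in
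$$(H_0\ominus\mathbb C)\oplus\bigoplus_{0\ne\chi\in D}H_\chi.$$

The first summand is nonzero by (c). By (b), it consists of $n$ copies of each cell of type (B). Each $H_\chi$ with $\chi\neq0$ is nonzero, since it contains the function $u\mapsto\chi(u(1))$. The elements of $V$ give $G$-equivalences between the spaces $H_\chi$ along an orbit. So the cells of type (A) attached to the orbit of $\chi$ occur $\#(V\chi\cap D)$ times.

By (a), the cells have simple spectrum and are pairwise disjoint. Therefore $\mathcal M(T)=\{n\}\cup E'=E$.

### (3)⇒(1)

Suppose that $G$ has a quaternionic part. By Lemma 2.1, the central element $s\in\ell^1(G)\subset C^*(G)=C^*_r(G)$ has an isolated spectral value $-1/d$. Let $p\in C^*(G)$ be its spectral projection. The algebra $pC^*(G)$ has a separating family of quaternionic irreducible representations of dimension $d$.

It follows that all its irreducible representations have dimension at most $d$. Those of dimension $d$ form a nonempty open subset $\mathcal U$ of the dual. Each member of $\mathcal U$ is a limit of quaternionic members, and the convergence can be realized by matrices [Di, §§3.5–3.6]. The associated antiunitaries have a convergent subsequence. So all members of $\mathcal U$ are quaternionic.

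Let $T$ be a free action. For each finite subset of $G\setminus\{1\}$, there are sets of arbitrarily small positive measure that are disjoint from their translates by this subset. Hence $U_T$ weakly contains $\lambda$ and is faithful on $C^*(G)$. Therefore the ideal corresponding to $\mathcal U$ acts nontrivially. On its essential subspace, $U_T$ is a direct integral of multiples of members of $\mathcal U$.

These representations are self-conjugate, so complex conjugation preserves the fibers. If $U_T$ had simple spectrum, it would induce on almost every fiber an antiunitary involution commuting with a quaternionic irreducible representation. This is impossible. ∎

## 5. Concluding remarks

Condition (1) is easy to test, because the coefficient of $s$ at $t$ is the density of the set of square roots of $t$. For a torsion free nilpotent group, square roots are unique and $s=0$. For an ICC group, $s$ is a nonnegative scalar. For the group $\langle a,b\mid b^4=1,\ bab^{-1}=a^{-1}\rangle$, we have $s=b^2/2$.

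If $G$ has a quaternionic part, the last argument of Section 4 shows that every set $\mathcal M(T)$ of a free action contains an even number or $\infty$. We do not know whether this restriction is the only one. Our construction also does not give the set $\{\infty\}$.

Amenability enters both through the mean $\mathfrak m$ and through the Følner leaves of Lemma 3.2. The method says nothing about free actions of groups with property (T).
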